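\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Cer}{Cer}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\lcm}{lcm}

\title[The vanishing range of modified diagonal cycles]{The Sharp Vanishing Range for Modified Diagonal Cycles and Beauville Components of a Curve}
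\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus $g\ge 2$ with a divisor $e$ of degree 1. Lagarde, Moakher, Porzio, Rawson and Trejos Su\'arez proved that the Beauville component $[C]^e_{(s)}$ of the curve class vanishes if and only if the modified diagonal $\Gamma^{s+2}(C,e)$ does. We find the exact range of this vanishing for $e=K_C/(2g-2)$, in every characteristic: it holds on all curves if $s\ge g-1$, and fails on the generic curve if $s\le g-2$. More generally, we decide it for every combination $e$ of the canonical class and the marked points of a generic pointed curve. The vanishing comes from the fact that any cycle supported on the theta divisor has trivial top Beauville component. Over $\mathbb C$ we give the optimal bound for the dimension of the locus of divisors $e$ at which vanishing occurs. Finally, we prove an integral form of the equivalence for all $s$, and bound the order of the Ceresa cycle in terms of the order of $\Gamma^3(C,e)$ and the gonality alone.
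\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a smooth projective connected curve $C$ of genus $g\ge2$ over an algebraically closed field $k$, and write $J$ for its Jacobian. A divisor $e$ of degree 1 determines an Abel--Jacobi map $\iota_e\colon x\mapsto x-e$, and hence a one-cycle $[C]^e=\iota_{e,*}[C]$ on $J$. With rational coefficients, this cycle splits into Beauville components
\[
[C]^e=[C]^e_{(0)}+\dots+[C]^e_{(g-1)},\qquad [n]_*[C]^e_{(s)}=n^{s+2}[C]^e_{(s)}.
\]
Twice the sum of the odd components is the Ceresa cycle $\Cer(C,e)=[C]^e-[-1]_*[C]^e$.

On the powers of $C$ one has the modified diagonals of Gross and Schoen \cite{GS95},
\[
\Gamma^n(C,e)=\sum_{\varnothing\ne I\subseteq\{1,\dots,n\}}(-1)^{n-|I|}\,\pr_I^*\big(\Delta_C^{(|I|)}\big)\cdot\prod_{i\notin I}\pr_i^*e\ \in\CH_1(C^n),
\]
where $\Delta^{(m)}_C\subset C^m$ is the small diagonal. Our starting point is the following comparison, due to Lagarde, Moakher, Porzio, Rawson and Trejos Su\'arez.

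\begin{theorem}[{\cite[Theorem A]{LMPRT}}]\label{source}
Let $s\ge1$. In Chow groups with rational coefficients, $[C]^e_{(s)}=0$ if and only if $\Gamma^{s+2}(C,e)=0$.
\end{theorem}

The case $s=1$ goes back to Zhang \cite[Theorem 1.5.5]{Zha10}, and the case where $e$ is a point to Moonen and Yin \cite{MY16}. For $s=1$, vanishing forces $e$ to equal $\xi:=K_C/(2g-2)$, which makes $\xi$ the preferred base divisor. We sharpen Theorem \ref{source} in three ways. We determine for which $s$ its two conditions hold, we show how they constrain $e$, and we keep track of torsion.

Both conditions hold for $s\ge g$. Yin showed that this bound is sharp when $e$ is the marked point of the generic pointed curve in characteristic zero (see \cite[\S4]{MY16}). For $e=\xi$, the generic curve has $[C]^\xi_{(1)}\neq0$ exactly when $g\ge3$ \cite{Cer83,Fak96}, and $[C]^\xi_{(2)}\ne0$ exactly when $g\ge4$ \cite[Theorem C]{LMPRT}. For larger $s$ and a very general complex curve, Voisin \cite{Voi14} proved non-vanishing, even modulo algebraic equivalence, for $g>s(s+3)/2$. Drakengren \cite[Theorem 1.3]{Dra26} recently proved that a related zero-cycle is non-zero for $g\ge 2s$. By \cite[Proposition 3.5]{LMPRT} this gives $[C]^\xi_{(s)}\neq0$ for $2\le s\le g/2$, the widest range known to us. Our first theorem gives the exact range.

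\begin{maintheorem}\label{thmA}
Let $g\ge2$, and let the characteristic be arbitrary.
\begin{enumerate}
\item Every curve of genus $g$ satisfies $[C]^\xi_{(s)}=0$ and $\Gamma^{s+2}(C,\xi)=0$ for all $s\ge g-1$.
\item The generic curve of genus $g$ satisfies $[C]^\xi_{(s)}\ne0$ and $\Gamma^{s+2}(C,\xi)\ne0$ for $1\le s\le g-2$.
\end{enumerate}
\end{maintheorem}

This is the case $r=0$ of the next statement, which adds an explicit third condition to Theorem~\ref{source}.

\begin{maintheorem}\label{thmB}
For $s\ge1$ and $e\in\CH_0(C)$ of degree $1$, consider the conditions
\begin{enumerate}
\item[(i)] $[C]^e_{(s)}=0$;
\item[(ii)] $\Gamma^{s+2}(C,e)=0$;
\item[(iii)] either $s\ge g$, or $s=g-1$ and $me+D=\frac12K_C$ in $\CH_0(C)$ for some integer $m\ge1$ and some divisor $D\ge0$ with integer coefficients.
\end{enumerate}
On every curve, \textup{(iii)} implies \textup{(i)} and \textup{(ii)}. If $(C,x_1,\dots,x_r)$ is a generic pointed curve and $e$ is a rational linear combination of $K_C,x_1,\dots,x_r$, then the three conditions are equivalent.
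\end{maintheorem}

The case $g=3$ of Theorem \ref{thmA}(1) was obtained in \cite{LMPRT} by a computation with Polishchuk's tautological relations. We argue differently. The equation in (iii) places a multiple of the curve inside a symmetric theta divisor $\Theta$, up to a torsion translate, and we show that \emph{every} cycle supported on $\Theta$ has trivial top Beauville component (Theorem \ref{theta}). For non-vanishing, we pass to zero-cycles and degenerate $C$ to a chain of elliptic curves. Degenerations of compact type were used for similar purposes by Fakhruddin \cite{Fak96}, Yin \cite{Yin15} and Drakengren \cite{Dra26}.

Zhang's constraint $e=\xi$ says in particular that $e$ cannot move when $s=1$. We extend this to all $s$, on an arbitrary complex curve.

\begin{maintheorem}\label{thmC}
Let $k=\mathbb C$ and $1\le s\le g-1$. If $Y\subseteq\Pic^1_C$ is a closed subvariety such that $\Gamma^{s+2}(C,e)=0$ for all $e\in Y(\mathbb C)$, then $\dim Y\le s-1$. The bound is attained for every $s$ if $C$ is hyperelliptic, and for every $C$ if $s=g-1$.
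\end{maintheorem}

Finally we consider integral coefficients. Let $\ell\in\CH^1(J\times J;\Z)$ be the class of the Poincar\'e bundle. For an integral divisor $e$ of degree 1, set
\[
\Phi^n(C,e)=\pr_{J,*}\big((\iota_e\times\id_J)^*\ell^{\,n}\big)\in\CH^{n-1}(J;\Z).
\]
Modulo torsion, $\Phi^{s+2}(C,e)$ is the Fourier transform of $(s+2)!\,[C]^e_{(s)}$. So part (1) below becomes Theorem \ref{source} after tensoring with $\Q$.

\begin{maintheorem}\label{thmD}
Let $e$ be an integral divisor of degree $1$, and let $d\ge1$. The following hold in Chow groups with integral coefficients.
\begin{enumerate}
\item Let $n\ge3$. If $d$ kills $\Gamma^n(C,e)$, then $d$ kills $\Phi^n(C,e)$. If $d$ kills $\Phi^n(C,e)$, then $n!\,d$ kills $\Gamma^n(C,e)$.
\item Let $g\ge3$ and $N=\max\{3,\gon(C)\}$. If $d$ kills $\Gamma^3(C,e)$, then $\frac12\lcm(1,\dots,N)\cdot d$ kills $\Cer(C,e)$.
\end{enumerate}
\end{maintheorem}

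Part (2) is proved in \cite[Theorem D]{LMPRT} with the factor $M_{g+1}=2^{g-1}\prod_{3\le p\le g+1}p^{\lfloor g/(p-1)\rfloor}$, the product being over primes. Our factor divides $M_{g+1}$ and does not depend on the genus once the gonality is fixed. Since $\gon(C)\le (g+3)/2$, the values $12$, $360$, $720$, $30240$ for $g=3,4,5,6$ can be replaced by $3$, $3$, $6$, $6$.

\begin{remark}
Three questions are not settled here. We do not know whether Theorem \ref{thmA}(2) holds for all divisors $e$ over $k$, beyond those of Theorem \ref{thmB}. We do not know whether $\Gamma^n(C,e)=0$ always implies $\Gamma^{n+1}(C,e)=0$; compare \cite[Theorem B]{LMPRT}. We also do not know the optimal constants in Theorem \ref{thmD}.
\end{remark}

\subsection*{Outline}
Section \ref{secJ} treats cycles supported on the theta divisor. Section \ref{secDiag} contains the degeneration argument and completes the proofs of Theorems \ref{thmA} and \ref{thmB}. Theorem \ref{thmC} is proved in Section \ref{secBase}, and Theorem \ref{thmD} in Section \ref{secInt}.

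\subsection*{Notation and Conventions}
We write $\CH(-)$ for Chow groups with rational coefficients and $\CH(-;\Z)$ for integral ones. Since $J(k)$ is divisible, every $e\in\CH_0(C)$ of degree 1 has an integral representative, unique up to torsion. We choose one; cycles with rational coefficients do not depend on the choice \cite[\S2.1]{LMPRT}. We fix an integral divisor $\kappa$ with $2\kappa\sim K_C$. The map $\sigma_n\colon C^n\to J$ sends $(x_i)$ to $\sum\iota_e(x_i)$.

A pointed curve $(C,x_1,\dots,x_r)$ over $k$ is \emph{generic} if its moduli point is the generic point of $M_{g,r}$ over the prime field. If $k$ is uncountable, very general pointed curves are generic. Field extensions are injective on $\CH(-)$. Hence, in a given characteristic, the vanishing statements we consider hold for one generic pointed curve if and only if they hold for all.

\section{Cycles on Jacobians}\label{secJ}

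\subsection{The Beauville decomposition}
We recall some facts from \cite{Bea83,Bea86,DM91}, valid on any abelian variety. There is a decomposition
\[
\CH^j(J)=\bigoplus_{s\le j}\CH^j_{(s)}(J),
\]
where $[n]^*$ acts on $\CH^j_{(s)}(J)$ as $n^{2j-s}$. Equivalently, $[n]_*$ acts on $\CH_{i,(s)}(J):=\CH^{g-i}_{(s)}(J)$ as $n^{2i+s}$. The index $s$ is additive under both the intersection product and the Pontryagin product $\star$. Only $s\ge0$ occurs for cycles of dimension 0 or 1. The Fourier transform $\mathscr F(z)=\pr_{2,*}(\pr_1^*z\cdot\exp\ell)$ maps $\CH_{i,(s)}(J)$ isomorphically onto $\CH^{i+s}_{(s)}(J)$, and turns $\star$ into the intersection product.

Any Pontryagin product of $g+1$ zero-cycles of degree 0 vanishes. We can therefore define
\[
\lambda(y)=\log[y]=\sum_{j=1}^g\frac{(-1)^{j-1}}{j}\,([y]-[0])^{\star j},\qquad y\in J(k).
\]
The map $\lambda$ is a homomorphism $J(k)\to\CH_{0,(1)}(J)$, so it extends to rational divisors of degree 0. We have $[y]_{(j)}=\lambda(y)^{\star j}/j!$. In particular, translation by a torsion point acts trivially on $\CH(J)$.

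\subsection{Cycles supported on the theta divisor}
Let $\Theta\subset J$ be the image of
\[
\alpha\colon C^{g-1}\longrightarrow J,\qquad (x_1,\dots,x_{g-1})\mapsto x_1+\dots+x_{g-1}-\kappa.
\]
This is a symmetric theta divisor, and we write $\theta\in\CH^1_{(0)}(J)$ for its class. The proof of the next theorem uses a relative form of Mattuck's expression for the class of a point as a Chern class of a Picard bundle \cite{Mat61}.

\begin{theorem}\label{theta}
If $z\in\CH_i(J)$ is represented by a cycle supported on $\Theta$, then $z_{(g-i)}=0$.
\end{theorem}

\begin{proof}
Since $\CH^j_{(s)}(J)=0$ for $s>j$, the subspace
\[
\mathfrak p=\bigoplus_{j}\bigoplus_{s<j}\CH^j_{(s)}(J)
\]
is an ideal for the intersection product. We must show that $z\in\mathfrak p$. Put $S=C^{g-1}$. As $S\to\Theta$ is proper and surjective, we can write $z=\alpha_*z'$ with $z'\in\CH_i(S)$.

Let $\mathscr P$ be the universal line bundle on $C\times J$, normalized to be trivial on $\{x\}\times J$ for some $x\in C(k)$. Let $\mathscr D\subset C\times S$ be the universal divisor. Pull both back to $C\times S\times J$, and let $\pi$ be the projection to $S\times J$. In $K_0(S\times J)$ consider
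\[
F=R\pi_*\mathscr P(\kappa),\qquad G=R\pi_*\mathscr P(\kappa-\mathscr D),\qquad V=\pi_*\big(\mathscr P(\kappa)|_{\mathscr D}\big).
\]
Then $-G=V-F$. The class $V$ is a vector bundle of rank $g-1$. The class $F$ is pulled back from a class on $J$, which we also denote by $F$.

We first claim that $c_j(-F)\in\mathfrak p$ for $j\ge1$. Write $a=c_1(\mathscr P)$. The Todd class of $C$ is $1-\kappa$, so Grothendieck--Riemann--Roch gives
\[
\ch(F)=\pr_{J,*}\big(\exp(a)(1+\kappa)(1-\kappa)\big)=\pr_{J,*}\exp(a).
\]
Because $(\id\times[n])^*a=na$, the operator $[n]^*$ acts on $\ch_j(F)$ as $n^{j+1}$. Thus $\ch_j(F)\in\CH^j_{(j-1)}(J)\subset\mathfrak p$. For $j\ge1$, the class $c_j(-F)$ is a polynomial without constant term in $\ch_1(F),\dots,\ch_j(F)$. This proves the claim.

Next we compute $c_g(-G)$. Take an effective divisor $H$ on $C$ of large degree, and put $\mathscr M=\mathscr P(\kappa-\mathscr D)$. Then $G$ is represented by the map of vector bundles
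\[
\pi_*\mathscr M(H)\longrightarrow\pi_*\big(\mathscr M(H)|_H\big),
\]
of ranks $\deg H+1-g$ and $\deg H$. Its kernel at a point $(D,y)\in S\times J$ is $H^0(C,y+\kappa-D)$. Since $y+\kappa-D$ has degree 0, the kernel is non-zero exactly when $y=\alpha(D)$. The degeneracy locus is therefore supported on the graph $\Gamma_\alpha$, which is irreducible of the expected codimension $g$. By the Porteous formula \cite[Theorem 14.4]{Ful98}, we get $c_g(-G)=\nu[\Gamma_\alpha]$ for some integer $\nu>0$.

Since $c_g(V)=0$, this identity reads
\[
\nu[\Gamma_\alpha]=\sum_{j=1}^g\pr_J^*c_j(-F)\cdot c_{g-j}(V).
\]
Applying both sides to $z'$ as correspondences and using the projection formula, we obtain
\[
\nu z=\sum_{j=1}^gc_j(-F)\cdot\pr_{J,*}\big(\pr_S^*z'\cdot c_{g-j}(V)\big)\in\mathfrak p.\qedhere
\]
\end{proof}

\begin{corollary}\label{vanishing}
Suppose that $me+D=\kappa$ in $\CH_0(C)$, where $m\ge1$ is an integer and $D\ge0$ is an integral divisor. Then $[C]^e_{(g-1)}=0$ and $\Gamma^{g+1}(C,e)=0$.
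\end{corollary}

\begin{proof}
The map $x\mapsto mx+D-\kappa$ sends $C$ into $\Theta$, and it differs from $[m]\circ\iota_e$ by a torsion translation. Theorem \ref{theta} gives
\[
0=\big([m]_*[C]^e\big)_{(g-1)}=m^{g+1}[C]^e_{(g-1)}.
\]
The second assertion follows from Theorem \ref{source}.
\end{proof}

\section{Modified Diagonal Cycles of Generic Curves}\label{secDiag}

\subsection{From diagonal cycles to zero-cycles}
Number the factors of $C\times C^n$ by $0,1,\dots,n$. Write $\Delta_{0j}$ for the diagonal in the factors $0$ and $j$, and $e_j$ for the pullback of $e$ from the factor $j$. Expanding the product shows that
\begin{equation}\label{gammaproduct}
\Gamma^n(C,e)=\pr_{C^n,*}\prod_{j=1}^n(\Delta_{0j}-e_j).
\end{equation}
The following lemma is a variant of \cite[Proposition 3.6]{LMPRT}.

\begin{lemma}\label{tozero}
If $n\ge3$ and $\Gamma^n(C,e)=0$, then $\lambda(x-e)^{\star(n-1)}=0$ for every $x\in C(k)$.
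\end{lemma}

\begin{proof}
Intersect \eqref{gammaproduct} with $\pr_1^*x$ and push forward to the last $n-1$ factors. Since $e_1\cdot\pr_1^*x=0$, the result is $(x-e)^{\times(n-1)}$, which must therefore vanish. Applying $\sigma_{n-1,*}$ gives $([\iota_e(x)]-u)^{\star(n-1)}=0$, where $u=\iota_{e,*}(e)$.

We have $u_{(0)}=[0]$ and $u_{(1)}=\lambda(e-e)=0$. So $[\iota_e(x)]-u$ is the sum of $\lambda(x-e)$ and components of index at least 2. The component of index $n-1$ of its $(n-1)$-st power is thus $\lambda(x-e)^{\star(n-1)}$.
\end{proof}

Let $k_0$ be an algebraic closure of the prime field of $k$. Fix an elliptic curve $E$ over $k_0$, chosen ordinary if the characteristic is positive. The next lemma is classical; we recall its proof by the method of Bloch and Srinivas \cite{BS83}.

\begin{lemma}\label{elliptic}
Let $j\ge1$, let $L/k_0$ be a field extension, and let $(y_1,\dots,y_j)\in E^j(L)$ lie over the generic point of $E^j$. Then $([y_1]-[0])\times\dots\times([y_j]-[0])\ne0$ in $\CH_0(E^j_L)$.
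\end{lemma}

\begin{proof}
Suppose the cycle vanishes. Then the correspondence $\Pi=(\Delta_E-E\times\{0\})^{\otimes j}$ on $E^j\times E^j$ vanishes over the generic point of the first factor. It is therefore supported on $W\times E^j$ for some divisor $W$. Choose alterations of the components of $W$ \cite{dJ96}. We get a smooth projective $W'$ of pure dimension $j-1$ and a map $f\colon W'\to E^j$ such that $\Pi$ is in the image of $(f\times\id)_*$. As $\Pi^*$ is the identity on $H^1(E)^{\otimes j}$, it follows that
\[
H^1(E)^{\otimes j}\subseteq f_*H^{j-2}(W')(-1)
\]
in Betti or \'etale cohomology.

In characteristic zero this is impossible, because only the left side contains a non-zero class of type $(j,0)$. In positive characteristic, descend to a finite field $\mathbb F_q$. The Frobenius eigenvalues on the right side are $q$ times algebraic integers \cite{Del74}. The $j$-th power of the unit root of $E$ occurs on the left side and is not of this form.
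\end{proof}

\subsection{Degeneration to a chain of elliptic curves}

\begin{proposition}\label{chain}
Let $(C,x_0,\dots,x_r)$ be a generic pointed curve, with $r\ge0$. Let
\[
Z=b_0x_0+\dots+b_rx_r-c\,\kappa
\]
be a rational divisor of degree $0$ with all $b_\nu\neq0$.
\begin{enumerate}
\item We have $\lambda(Z)^{\star(g-1)}\ne0$.
\item If $r\ge1$ and $\lambda(Z)^{\star g}=0$, then for every $\nu$ there is an integer $n_\nu$ with $1\le n_\nu\le g-2$ and $b_\nu=c\,n_\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
After scaling $Z$, we may assume that the $b_\nu$ are integers and $c$ is an even integer. Fix an index $\nu$.

\emph{The family.} Let $L$ be an algebraic closure of the function field of $E^{2g-1+r}$. Name the coordinates of the generic point
\[
p_2,\dots,p_g,\quad q_1,\dots,q_{g-1},\quad \bar x_0,\dots,\bar x_r\ \in E(L).
\]
Take copies $E_1,\dots,E_g$ of $E_L$, and glue $q_i\in E_i$ to $p_{i+1}\in E_{i+1}$. Mark the point $\bar x_\nu$ on $E_1$, and the points $\bar x_\mu$ with $\mu\ne\nu$ on $E_g$. This gives a stable pointed curve $C_0$.

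On an \'etale chart of $\overline{\mathcal M}_{g,r+1}\otimes L$ at $C_0$, choose local coordinates which include smoothing parameters for the nodes. Substitute for these coordinates power series in $L[[t]]$ of valuation 1, algebraically independent over $L$. We obtain a pointed curve $\mathcal C$ over $L[[t]]$ with regular total space and special fibre $C_0$. Its geometric generic fibre is generic, so we may take it to be $(C,x_0,\dots,x_r)$. Since $C_0$ is of compact type, the line bundles of multidegree zero are parametrized by an abelian scheme with special fibre $E_1\times\dots\times E_g$.

\emph{The limit of $Z$.} Extend $Z$ to $\mathcal C$ using the relative dualizing sheaf and the marked sections. For $1\le i<g$, the extension has degree $d_i=b_\nu-\frac c2(2i-1)$ on $E_1\cup\dots\cup E_i$. Twisting by $\mathcal O_{\mathcal C}(E_1+\dots+E_i)$ adds $-q_i$ on $E_i$ and $p_{i+1}$ on $E_{i+1}$, and does not change the other restrictions. Twisting $d_i$ times for each $i$ produces a line bundle of multidegree zero. Its restrictions to the components are
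\begin{equation}\label{limit}
\begin{aligned}
y_1&=b_\nu(\bar x_\nu-q_1),\\
y_i&=\big(b_\nu-c(i-1)\big)(p_i-q_i)\qquad(1<i<g),\\
y_g&=\textstyle\sum_{\mu\ne\nu}b_\mu(\bar x_\mu-p_g).
\end{aligned}
\end{equation}
Thus $Z$ specializes to $y=(y_1,\dots,y_g)$.

\emph{The non-vanishing criterion.} We claim that $\lambda(Z)^{\star j}\ne0$ whenever at least $j$ of the $y_i$ are non-zero. The cycle $\lambda(Z)^{\star j}$ is a rational combination of the points $[nZ]$, with coefficients depending only on $g$ and $j$. The specialization map on Chow groups \cite[\S20.3]{Ful98} therefore sends it to $\lambda(y)^{\star j}$.

Choose a set $I$ of $j$ indices with $y_i\ne0$, and push forward to $\prod_{i\in I}E_i$. On an elliptic curve we have $\lambda(y_i)=[y_i]-[0]$ and $\lambda(y_i)^{\star2}=0$. The image of $\lambda(y)^{\star j}$ is thus $j!$ times the exterior product of the cycles $[y_i]-[0]$ for $i\in I$. The expressions in \eqref{limit} involve disjoint sets of coordinates of the generic point, so $(y_i)_{i\in I}$ lies over the generic point of $E^j$. The claim follows from Lemma \ref{elliptic}.

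\emph{Conclusion.} If $r=0$, then $b_0=c(g-1)$, and $y_1,\dots,y_{g-1}$ are all non-zero. If $r\ge1$, then $y_1$ and $y_g$ are non-zero, and at most one other $y_i$ vanishes because $b_\nu\neq0$. This proves (1). Under the hypotheses of (2), some $y_i$ with $1<i<g$ must vanish, and we take $n_\nu=i-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Conditions (i) and (ii) are equivalent by Theorem \ref{source}. They follow from (iii) by Corollary \ref{vanishing} and the vanishing of $\CH_{1,(s)}(J)$ for $s\ge g$.

Now assume (ii) for a generic pointed curve, and write $e=c\,\kappa-\sum_{\nu=1}^rb_\nu x_\nu$. After forgetting some marked points, we may assume that all $b_\nu$ are non-zero. Extend the base field to an algebraic closure of $k(C)$, and let $x_0$ be the generic point of $C$. Then $(C,x_0,\dots,x_r)$ is generic, and Proposition \ref{chain} applies to $Z=x_0-e$ with $b_0=1$. Lemma \ref{tozero} gives $\lambda(Z)^{\star(s+1)}=0$, so $s\ge g-1$ by Proposition \ref{chain}(1).

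Suppose that $s=g-1$. If $r=0$, then $(g-1)e=\kappa$. If $r\ge1$, Proposition \ref{chain}(2) gives $c=1/n_0$ and $b_\nu=n_\nu/n_0$, so that $n_0e+\sum_{\nu\ge1}n_\nu x_\nu=\kappa$. In both cases (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $(g-1)\xi=\kappa$, condition (iii) for $e=\xi$ says exactly that $s\ge g-1$.
\end{proof}

\section{Varying the Base Divisor}\label{secBase}

In this section $k=\mathbb C$. We use the following form of Mumford's theorem \cite[Chapter 10]{Voi03}. Let $f_j\colon T\to X$ be finitely many morphisms of smooth projective varieties, and let $c_j\in\Q$. If $\sum c_j[f_j(t)]=0$ in $\CH_0(X)$ for all $t\in T(\mathbb C)$, then $\sum c_jf_j^*\omega=0$ for every holomorphic form $\omega$ of positive degree. Our argument is modelled on Voisin's dimension estimate for the locus where $([y]-[0])^{\star s}=0$ \cite[Proposition 2.1]{Voi18}.

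\begin{proof}[Proof of Theorem \ref{thmC}]
We may assume that $Y$ is irreducible. Consider the maps
\[
\rho\colon C^g\to\Pic^1_C,\quad \underline x\mapsto x_1+\dots+x_g-\kappa,\qquad\quad f_j\colon C^g\to J,\quad\underline x\mapsto x_j-\rho(\underline x).
\]
The map $\rho$ is surjective. Let $T$ be a resolution of a component of $\rho^{-1}(Y)$ dominating $Y$.

We have $\iota_e^*\theta=\kappa+e$ by \cite[Lemma 2.5]{LMPRT}. Hence $\theta\cdot[C]^e=\sum_j[f_j(\underline x)]$ for $e=\rho(\underline x)$. Choose $c_1,\dots,c_{g+1}\in\Q$ with $\sum_nc_nn^i=\delta_{is}$ for $0\le i\le g$. Then
\[
\theta\cdot[C]^e_{(s)}=\big(\theta\cdot[C]^e\big)_{(s)}=\sum_{n,j}c_n[nf_j(\underline x)].
\]
By Theorem \ref{source}, this cycle vanishes for $e\in Y(\mathbb C)$. Since $[n]^*$ acts on holomorphic $s$-forms as $n^s$, Mumford's theorem shows that $\sum_jf_j^*\omega$ vanishes on $T$ for every $\omega\in H^0(J,\Omega^s_J)$.

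We identify invariant forms on $J$ with those on $\Pic^1_C$. Take $\omega=\omega_1\wedge\dots\wedge\omega_s$, where the $\omega_i$ are invariant one-forms. Let $\omega_{ij}$ be the pullback of $\omega_i|_C$ along the $j$-th projection of $C^g$. Then $\rho^*\omega_i=\sum_j\omega_{ij}$ and $\omega_{ij}\wedge\omega_{i'j}=0$, so
\[
\sum_{j=1}^gf_j^*\omega=(-1)^s\sum_{j=1}^g\bigwedge_{i=1}^s(\rho^*\omega_i-\omega_{ij})=(-1)^s(g-s)\,\rho^*\omega.
\]
As $s<g$, all invariant $s$-forms vanish on the smooth locus of $Y$. Therefore $\dim Y\le s-1$.

We turn to sharpness. For $s=g-1$, Corollary \ref{vanishing} with $m=1$ applies to the divisors $e=\kappa-x_1-\dots-x_{g-2}$, which form a subvariety of dimension $g-2$.

Finally, let $C$ be hyperelliptic with a Weierstrass point $w$. Then $\Cer(C,w)=0$. By Zhang's theorem (see \cite[\S5.1]{LMPRT}), this implies $\Gamma^3(C,w)=0$ and $[C]^w=[C]^w_{(0)}$. Lemma \ref{tozero} gives $[\iota_w(x)]=[0]+\lambda(x-w)$ for all $x$. The divisors $e=sw-x_1-\dots-x_{s-1}$ form a subvariety of dimension $s-1$, and for each of them
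\[
[C]^e=[C]^w\star[\iota_w(x_1)]\star\dots\star[\iota_w(x_{s-1})]
\]
has no component of index $s$. By Theorem \ref{source}, $\Gamma^{s+2}(C,e)=0$.
\end{proof}

\section{Integral Aspects}\label{secInt}

In this section equalities hold in integral Chow groups, unless we say that they hold rationally. We use two facts about a smooth projective variety over $k$. Its group of zero-cycle classes of degree 0 is divisible. The kernel of the Albanese map on this group is torsion-free, by the theorem of Ro\u{\i}tman and Milne \cite{Roi80,Mil82}.

\subsection{The integral equivalence}
Put $\ell_e=(\iota_e\times\id_J)^*\ell$ and $\pi_1=\Delta_C-e\times C-C\times e$. The correspondence $\pi_1$ is idempotent and kills $[C]$. As in \cite[\S3.1]{LMPRT}, set
\[
B^n(C,e)=(\pi_1^{\otimes n})_*\Delta_C^{(n)}=\pr_{C^n,*}\prod_{j=1}^n(\Delta_{0j}-e_0-e_j).
\]
Write $e=\sum m_iz_i$ with $z_i\in C(k)$, and put $\gamma=\sum m_i(z_i-e)^{\times(n-1)}$. Comparison with \eqref{gammaproduct} gives
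\begin{equation}\label{BvsGamma}
B^n(C,e)=\Gamma^n(C,e)-\sum_{j=1}^n\widehat{\pr}_j^{\,*}\gamma,
\end{equation}
where $\widehat{\pr}_j$ omits the $j$-th factor. The proof below is a version without denominators of the Fourier computations in \cite[\S4]{LMPRT}.

\begin{proof}[Proof of Theorem \ref{thmD}\textup{(1)}]
Apply the correspondence $\prod_j(\pr_j\times\id_J)^*\ell_e$, from $C^n$ to $J$, to the cycle $\Gamma^n(C,e)$. The small diagonal contributes $\Phi^n(C,e)$. Every other term contributes a multiple of the divisor class $\sum m_i\,\ell|_{\{\iota_e(z_i)\}\times J}$. This class is zero, because $\ell$ is biadditive and $\sum m_i\iota_e(z_i)=0$ in $J(k)$. This proves the first implication.

For the second, we have $(\iota_e\times\iota_e)^*\ell=-\pi_1$ integrally, by \cite[Lemma 2.6]{LMPRT}. Biadditivity then gives
\[
\sigma_n^*\Phi^n(C,e)=(-1)^n\pr_{C^n,*}\Big(\sum_{j=1}^n(\Delta_{0j}-e_0-e_j)\Big)^n.
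\]
Expand the power. A monomial omitting the $j$-th summand yields a class pulled back along $\widehat{\pr}_j$, and such a class is killed by $\pi_1^{\otimes n}$. Hence
\[
(\pi_1^{\otimes n})_*\sigma_n^*\Phi^n(C,e)=(-1)^nn!\,B^n(C,e).
\]
If $d$ kills $\Phi^n(C,e)$, then $n!\,d$ kills $B^n(C,e)$. By \cite[Proposition 3.6]{LMPRT}, the cycle $\gamma$ is torsion whenever $B^n(C,e)$ is. Since $n-1\ge2$, the pushforward of $\gamma$ to each factor $C$ is zero, so $\gamma$ lies in the Albanese kernel. Thus $\gamma=0$, and $\Gamma^n(C,e)=B^n(C,e)$ by \eqref{BvsGamma}.
\end{proof}

\subsection{The order of the Ceresa cycle}
For a Laurent polynomial $f=\sum f_jT^j$ with integer coefficients, put $\langle f\rangle=\sum f_j[j]_*[C]^e$. Let $D_n=\langle(T-1)^n\rangle$.

\begin{lemma}\label{differences}
Suppose that $d\ge1$ kills $\Gamma^3(C,e)$. Then $dD_n=0$ for all $n\ge3$, and
\[
d\Cer(C,e)=d(2D_1-D_2).
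\]
Rationally, $[C]^e=[C]^e_{(0)}$, and $[\iota_e(x)]-[0]=\lambda(x-e)$ has square zero for every $x\in C(k)$.
\end{lemma}

\begin{proof}
The last assertion follows from Lemma \ref{tozero}. It shows that $\iota_{e,*}(e)-[0]$ is torsion. This class lies in the Albanese kernel, so $\iota_{e,*}(e)=[0]$.

Consequently, the pushforward of $\Gamma^3(C,e)$ along $(x,y,z)\mapsto\iota_e(x)+\iota_e(y)+j\iota_e(z)$ is $\langle(T-1)^2(T^j-1)\rangle$. As $j$ runs over $\Z$, these polynomials span the ideal generated by $(T-1)^3$ in $\Z[T^{\pm1}]$. So $d\langle f\rangle=0$ for every $f$ in this ideal. This gives $dD_n=0$ for $n\ge3$. It also gives the formula for $d\Cer(C,e)$, because
\[
T-T^{-1}\equiv2(T-1)-(T-1)^2\pmod{(T-1)^3}.
\]
Finally, as in Zhang's argument, we have rationally $0=D_3=\sum_s(3^{s+2}-3\cdot2^{s+2}+3)[C]^e_{(s)}$, and the coefficients with $s\ge1$ are non-zero.
\end{proof}

We now divide $D_n$ by $n$ integrally. Applying Newton's identities to the fibres of a pencil is an idea of Colombo and van Geemen \cite{CvG93}. For $e$ a point, related integral classes on symmetric powers were studied by Moonen and Polishchuk \cite{MP10}. All products below are Pontryagin products, and we write $1$ for $[0]$.

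\begin{lemma}\label{pencil}
Let $\varphi\colon C\to\PP^1$ be a finite separable map of degree $m$. Take a fibre $w_1+\dots+w_m$, and set $Q(t)=\prod_i\big(1+([\iota_e(w_i)]-1)t\big)$. There are classes $\Lambda_n\in\CH_1(J;\Z)$ with $n\Lambda_n=(-1)^{n-1}D_n$ such that
\[
P(t):=Q(t)\sum_{n\ge1}\Lambda_nt^n
\]
is a polynomial of degree at most $m$ with $P(1)=0$.
\end{lemma}

\begin{proof}
Let $K^{\mathrm{sep}}$ be a separable closure of $K=k(\PP^1)$, and let $R$ be the ring of Galois invariants in the group ring $\Z[J(K^{\mathrm{sep}})]$. An element $z\in R$ is a zero-cycle on $J_K$. The class of its closure $\bar z$ in $\PP^1\times J$ can be written uniquely as $[\PP^1]\times z_0+[\mathrm{pt}]\times z_1$. Here $z_0$ is the class of any fibre of $\bar z$, and $z_1=\pr_{J,*}\bar z$.

For $z,z'\in R$, the pullbacks of $\bar z$ and $\bar z'$ to $\PP^1\times J\times J$ meet properly, in curves finite over $\PP^1$. The pushforward of their intersection product along the addition map is therefore the closure of $zz'$. It follows that $z\mapsto z_0+z_1h$ is a ring homomorphism $R\to\CH_*(J;\Z)[h]/(h^2)$.

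Let $\eta_1,\dots,\eta_m\in C(K^{\mathrm{sep}})$ be the points of the generic fibre of $\varphi$. Put $v_i=[\iota_e(\eta_i)]-1$ and $U(t)=\prod_i(1+v_it)\in R[t]$. The image of $U(t)$ has the form $Q(t)+P(t)h$, where $\deg P\le m$ and $P(0)=0$. The fibres of $\varphi$ are linearly equivalent, so $U(1)=[\sum_i\iota_e(\eta_i)]$ is a point defined over $k$. Hence $P(1)=0$.

Define $\Lambda(t)=\sum\Lambda_nt^n$ to be the power series $P(t)/Q(t)$. The logarithmic derivative
\[
\frac{U'(t)}{U(t)}=\sum_{n\ge1}(-t)^{n-1}\sum_iv_i^n
\]
maps to $Q'(t)/Q(t)+\Lambda'(t)h$. The closure of $\sum_i[j\iota_e(\eta_i)]$ is $(\varphi,j\iota_e)_*[C]$, so the $h$-coefficient of the image of $\sum_iv_i^n$ is $D_n$. Comparing coefficients gives $n\Lambda_n=(-1)^{n-1}D_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}\textup{(2)}]
A non-constant map $C\to\PP^1$ of minimal degree is separable. Apply Lemma \ref{pencil} to it, and write $Q(t)=\sum Q_jt^j$. We have $\deg P\le N\le g$.

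By Lemma \ref{differences}, $nd\Lambda_n=0$ for $n\ge3$. For $j\ge1$ the zero-cycle $Q_j$ has degree 0. It is therefore divisible and annihilates torsion classes, so
\begin{equation}\label{Pformula}
P(t)=Q(t)(\Lambda_1t+\Lambda_2t^2)+\sum_{n\ge3}\Lambda_nt^n.
\end{equation}

We claim that $Q_j=0$ for $j\ge N-1$. We first work rationally. Lemma \ref{differences} gives
\[
Q_j=Q_1^{\star j}/j!\in\CH_{0,(j)}(J),\qquad \Lambda_1=-\Lambda_2=[C]^e_{(0)}.
\]
The coefficient of $t^{N+1}$ in \eqref{Pformula} is thus $(Q_N-Q_{N-1})\star[C]^e_{(0)}=0$. Separating Beauville components, we get $Q_{N-1}\star[C]^e_{(0)}=0$. We have $\mathscr F([C]^e_{(0)})=-\theta$ (see \cite{Bea83,CvG93}), so $\theta\cdot\mathscr F(Q_{N-1})=0$. By K\"unnemann's hard Lefschetz theorem \cite{Kun93}, intersection with $\theta^{g-j}$ is injective on $\CH^j_{(j)}(J)$. Since $N-1<g$, we conclude that $Q_{N-1}=0$ rationally.

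Hence $Q_j$ is torsion for all $j\ge N-1$. As $j\ge2$, it is a sum of products of at least two zero-cycles of degree 0, and so lies in the Albanese kernel. This proves the claim.

Equation \eqref{Pformula} now shows that $\Lambda_n=0$ for $n>N$. The class $Q(1)$ is that of a point, so it is invertible, and $P(1)=0$ gives $\Lambda_1+\dots+\Lambda_N=0$. By Lemma \ref{differences},
\[
d\Cer(C,e)=2d(\Lambda_1+\Lambda_2)=-2d(\Lambda_3+\dots+\Lambda_N).
\]
Since $nd\Lambda_n=0$ for $3\le n\le N$, the right side is killed by $\frac12\lcm(1,\dots,N)$.
\end{proof}

\end{document}
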